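\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ep}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\begin{document}

\title{Cycles with any number of turns: the Hilbert--Arnold problem for dissipative flows on surfaces and for maps of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A limit cycle on the two-torus may make any number of turns, and the usual estimates count cycles for which this number is fixed. We bound all cycles at once. If an analytic vector field on a closed surface has singular points, all of them hyperbolic, and its divergence is negative at the saddles, then the number of closed orbits is bounded in a whole $C^\infty$-neighborhood of the field. This solves the Hilbert--Arnold problem for such flows on every closed surface. The same method bounds the number of periodic attractors near any analytic map of the circle, with diffeomorphisms as the only exception. In particular, it proves Kozlovski's conjecture that generic families of critical circle maps have finite cyclicity.
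\end{abstract}

{\small 2020 Mathematics Subject Classification: 34C07, 37E10, 37E35, 37G15.

Keywords: limit cycles, Poincar\'e map, Hilbert--Arnold problem, Schwarzian derivative}

\section{Introduction}

A slow-fast system on the two-torus,
\begin{equation}\label{eq:sf}
\dot x=f(x,y,\ep),\qquad \dot y=\ep g(x,y,\ep),\qquad g>0,
\end{equation}
is governed by its Poincar\'e map, a circle diffeomorphism depending on $\ep$. Guckenheimer and Ilyashenko~\cite{GI} found that such a system can have canard cycles without any auxiliary parameter. Schurov~\cite{Sch} showed that this is generic when the slow curve is connected and contractible, and bounded the number of one-turn cycles by the number of folds. The folds do not control two-turn cycles~\cite{SS}. As $\ep$ varies, every number of turns occurs, and one is led to ask when the \emph{total} number of cycles in a family of flows is bounded.

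For generic finite-parameter families with a compact base, this is the Hilbert--Arnold problem. On the sphere it was solved for elementary singular points by Ilyashenko and Yakovenko~\cite{IY} and Kaloshin~\cite{Ka}. A recent preprint~\cite{Gu} derives the general case from~\cite{O}. On a surface with handles there is a new difficulty, since the cycles of one family lie in infinitely many homotopy classes. For nonsingular flows on the torus the answer is in fact negative, as Kozlovski~\cite{K1} observed and Shilin~\cite{Sh} proved in detail. Such flows come arbitrarily close to flows with all orbits closed.

Kozlovski conjectured in~\cite{K1} that a critical point of the Poincar\'e map removes this obstruction: a generic family of critical circle maps should have a bounded number of periodic attractors. He named the long cycles born from a neutral point as the hard part. Boundedness was known for trigonometric polynomial maps~\cite{Ya}. Finiteness for a single noninvertible analytic map is due to Martens, de Melo and van Strien~\cite{MMS}, and attractors of perturbed maps were studied in~\cite{K2}.

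We give positive answers both for flows and for maps. Call a vector field on a closed connected surface \emph{dissipative} if it has at least one singular point, all its singular points are hyperbolic, and its divergence is negative at every saddle. This is an open condition. Sinks, sources, saddle connections, multiple cycles and nontrivial recurrence are all allowed.

\begin{theorem}\label{thm:flows}
Every analytic dissipative vector field on a closed surface has a $C^\infty$-neighborhood on which the number of closed orbits is bounded.
\end{theorem}

Reversing time covers the case of positive divergence at all saddles. A periodic orbit of a map is \emph{nonrepelling} if its multiplier has modulus at most~$1$.

\begin{theorem}\label{thm:maps}
For every analytic map $P$ of the circle, of any degree, there are a number $M$ and a $C^\infty$-neighborhood of $P$ in which every map either is a diffeomorphism or has at most $M$ nonrepelling periodic orbits.
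\end{theorem}

The map $P$ may have neutral cycles and degenerate critical points, and the latter may split or disappear under the perturbation. The theorem also covers maps $Q$ of $[-1,1]$ into its interior: apply it to $\arccos\circ\, Q\circ\cos$.

\begin{corollary}\label{cor:HA}
Fix a compact base manifold and one of the following classes:
\begin{enumerate}
\item dissipative vector fields on a closed surface;
\item critical circle maps, that is, smooth orientation preserving homeomorphisms with a given positive number of critical points of given finite orders;
\item smooth circle maps other than monotone maps of degree $\pm1$.
\end{enumerate}
For an open dense set of smooth families in this class, and for every analytic family in it, the number of closed orbits (in case 1), periodic orbits (in case 2) or nonrepelling periodic orbits (in case 3) is bounded uniformly in the parameter.
\end{corollary}

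Case 2 is Kozlovski's conjecture. For diffeomorphisms we show that closeness to a periodic map is the only source of large numbers of cycles.

\begin{theorem}\label{thm:diff}
For every analytic circle map $P$ and every $\eta>0$ there are $M$ and a $C^\infty$-neighborhood of $P$ with the following property. If an orientation preserving diffeomorphism $Q$ in this neighborhood has more than $M$ periodic orbits, and $q$ is their period, then $|(Q^q)'-1|<\eta$ on the whole circle.
\end{theorem}

This applies to an analytic system~\eqref{eq:sf} with $\ep$ in a compact subset of $(0,\infty)$. We do not claim uniformity as $\ep\to0$, and we do not treat flows whose saddles have divergences of both signs. All our bounds come from compactness and are not explicit.

Section~\ref{sec:descr} explains the idea, and section~\ref{sec:long} contains the two lemmas on which everything rests. Theorem~\ref{thm:flows} is proved in sections~\ref{sec:poincare}--\ref{sec:growth}, and Theorem~\ref{thm:maps} in sections~\ref{sec:chains} and~\ref{sec:shape}. Section~\ref{sec:fam} contains the remaining proofs.

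\section{Description of the mechanism}\label{sec:descr}

This section is heuristic. Let a sequence of systems with more and more cycles converge to an analytic system. The return maps of these cycles are compositions of unboundedly many factors. We make no attempt to describe their combinatorics.

Instead we look at a cycle where its turns lie closest to each other. There a relatively large transversal interval meets the cycle only a few times. The preimages of this interval along the cycle then overlap boundedly, so their total length is bounded. Near a dissipative saddle or a critical point the Schwarzian derivative is negative, and these two facts together control distortion. This use of a shortest interval and of the Koebe principle is standard in one-dimensional dynamics, see~\cite{Sw,MMS}.

The main point is that the rescaled return maps have \emph{analytic} limits, although the systems are only smooth and the number of factors grows. If the number of cycles tends to infinity, such a limit must be the identity. We then continue the identity transversally until it closes up. This is impossible in the presence of a singular or critical point.

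\section{Long compositions}\label{sec:long}

All proofs deal with sequences indexed by $n$. We often suppress this index, take $n$ large and pass to subsequences. The letters $C$ and $c$ denote positive constants independent of $n$. Two standard facts will be used.
\begin{itemize}
\item A sequence converging in $C^\infty$ has a subsequence contained in a smooth one-parameter family, with the limit at parameter zero~\cite[2.8]{KM}.
\item If functions converge in $C^\infty$ on a compact interval to an analytic function that is not identically zero, their numbers of zeros are bounded, by Rolle's theorem.
\end{itemize}

Put $Nh=h''/h'$ and $Sh=(Nh)'-\frac12(Nh)^2$. The function $\phi=|h'|^{-1/2}$ satisfies
\begin{equation}\label{eq:convex}
\phi''=-\tfrac12\,Sh\cdot\phi .
\end{equation}
Let $h_0,\dots,h_m$ be diffeomorphisms of an interval $Y$ onto their images, where $h_0$ is affine and $F_j\circ h_j=h_{j-1}$. The chain rule gives
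\begin{equation}\label{eq:chain}
Sh_j=-\sum_{i=1}^j SF_i(h_i)\,(h_i')^2 .
\end{equation}
The first lemma is a form of the real Koebe principle.

\begin{lemma}\label{lem:koebe}
If $\sum_j |h_j(Y)|^2\sup_{h_j(Y)}\max(SF_j,0)\le 1/120$, then $|Nh_j(y)|\le 8/\dist(y,\partial Y)$ for all $j$ and $y$.
\end{lemma}

\begin{proof}
We may take $Y$ compact. Let $\rho(y)=\dist(y,\partial Y)$, let $K$ be the maximum of $\rho\,|Nh_j|$ over all $j$ and $y$, and suppose $K>8$. For $|z-y|\le\rho(y)/2K$ we have $|Nh_j(z)|\le 2K/\rho(y)$, so $|h_j'(z)|\ge|h_j'(y)|/e$. Hence $|h_j'|\le eK|h_j(Y)|/\rho$, and~\eqref{eq:chain} gives $Sh_j\ge-K^2/16\rho^2$.

Take $j$ and $y$ at which the maximum is attained, and write $N=Nh_j$. After a reflection, $N(y)=K/\rho(y)$. On $[y,y+\rho(y)/2]$ we have $N'\ge \frac12N^2-\frac14N(y)^2$. So $N$ increases there and $N'\ge\frac14N^2$. It therefore blows up within distance $4\rho(y)/K<\rho(y)/2$, which is absurd.
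\end{proof}

\begin{definition}
Suppose that for each $n$ we have a collection of interval maps $F$, each with a function $0<d\le1$ on its set of noncritical points. These collections are \emph{tame} if, for some $a>0$, every function
$$u\mapsto d(x)^2\,SF\bigl(x+d(x)u\bigr),\qquad |u|\le a,$$
is the sum of two real functions of the following kind. The first extends holomorphically to the disc $|u|\le a$ and is bounded there by $C$. The second tends to zero in every $C^k$-norm as $n\to\infty$, uniformly in $F$ and $x$.
\end{definition}

\begin{lemma}\label{lem:analytic}
Let $Y$ be a fixed neighborhood of $0$, let the maps $F_j$ come from tame collections, and let $m$ depend on $n$ arbitrarily. Suppose that
$$|Nh_j(0)|\le C\quad\text{for all } j,\qquad \sum_{j=1}^m\left(\frac{h_j'(0)}{d(h_j(0))}\right)^2\le C .$$
Then for any choice of $j=j(n)$, a subsequence of the maps $u_j=(h_j-h_j(0))/h_j'(0)$ converges in $C^\infty$ to an analytic function. The convergence holds on a neighborhood of $0$ that depends only on $Y$ and the constants.
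\end{lemma}

\begin{proof}
Put $\lambda_i=h_i'(0)$ and $s_i(u)=\lambda_i^2\,SF_i(h_i(0)+\lambda_iu)$. By~\eqref{eq:chain},
\begin{equation}\label{eq:ode}
u_j'''=\frac32\,\frac{(u_j'')^2}{u_j'}-u_j'\sum_{i=1}^j s_i(u_i)(u_i')^2,\qquad j=1,\dots,m,
\end{equation}
with $u_j(0)=0$, $u_j'(0)=1$ and $|u_j''(0)|\le C$. Tameness gives real holomorphic functions $\tilde s_i$ on a fixed disc such that $\sum\sup|\tilde s_i|\le C$ and, on the real diameter, $\sum\|s_i-\tilde s_i\|_{C^k}\to0$ for every $k$.

Replace $s_i$ by $\tilde s_i$ in~\eqref{eq:ode}, and regard the result as a first order system in $\mathbb C^{3m}$ with the maximum norm. On a ball of fixed radius about the initial point, its right-hand side is holomorphic, bounded and Lipschitz, with constants independent of $m$ and $n$. So its solution $(\tilde u_j)$ is holomorphic and uniformly bounded on a fixed disc. By Gronwall's inequality, $\max_j\|u_j-\tilde u_j\|_{C^2}\to0$ on a fixed real interval. Differentiating the equations gives the same in every $C^k$. Montel's theorem finishes the proof.
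\end{proof}

\section{Poincar\'e map}\label{sec:poincare}

Let $X$ be an analytic dissipative field and let $X_n\to X$ in $C^\infty$. We may assume that the $X_n$ lie in a smooth family and, passing to a double cover, that the surface is oriented. On each transversal we use an analytic coordinate that increases towards the right of the flow. All holonomy maps are then increasing.

Sinks and sources have neighborhoods that no closed orbit of $X_n$ enters. Put a short transversal across each separatrix near its saddle, and cover the rest of the surface by finitely many flow boxes. This gives a finite union $\Sigma$ of disjoint closed analytic transversal segments, contained in a union $\Sigma'$ of slightly longer ones, each shorter than $1$, with two properties.
\begin{itemize}
\item Every closed orbit of $X_n$ meets the middle half of some segment of $\Sigma$.
\item An arc of a closed orbit between successive points of $\Sigma$ either takes time at most $C$, or passes a saddle, going from the segment on a stable separatrix to the segment on an unstable one.
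\end{itemize}
We call the forward holonomy $F$ along such an arc a \emph{regular step} or a \emph{corner}, respectively. For small $\delta>0$, the inverse of a step is defined on the $\delta$-neighborhood of the end of the arc and takes values in $\Sigma'$. For a corner, this neighborhood has to be cut at the unstable separatrix.

A corner is a Dulac map $\xi\mapsto D_n(\xi)$, where $\xi$ and $D_n(\xi)$ are the distances to the separatrices. Let $D$ be the corresponding map of $X$. We use two known results.
\begin{itemize}
\item In a smooth family with a compact base, $D_\mu(\xi)=\xi^{\nu(\mu)}(A(\mu)+\psi(\xi,\mu))$. Here $\nu$ is the modulus of the ratio of the stable eigenvalue to the unstable one, and $A$ is positive and continuous. For every $k\ge0$, $(\xi\partial_\xi)^k\psi\to0$ as $\xi\to0$, uniformly in $\mu$ (Mourtada~\cite{Mo}; see also~\cite[Ch.~5]{Ro}).
\item For an analytic saddle, $D$ extends holomorphically to a sector $|\arg\xi|<1$, $|\xi|<\xi_0$, in which $D(\xi)/\xi^\nu\to A$ as $\xi\to0$ (Ilyashenko; see~\cite[\S24]{IY2}).
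\end{itemize}
Put $d=1$ for regular steps and $d=\xi$ for corners.

\begin{lemma}\label{lem:steps}
The steps form tame collections, their inverses are equicontinuous, and
\begin{equation}\label{eq:Sflow}
SF\le C-c/d^2 .
\end{equation}
For corners, $c\le \xi D_n'/D_n\le C$.
\end{lemma}

\begin{proof}
Regular steps are uniformly $C^\infty$-close to holonomy maps of $X$ over bounded times. These are holomorphic on discs of a fixed radius, so the claims hold for regular steps.

For corners, Mourtada's formula gives equicontinuity and the last assertion. It also shows that $\xi^2SD_n-\frac12(1-\nu_n^2)$ tends to zero as $\xi\to0$, together with all its $\xi\partial_\xi$-derivatives and uniformly in $n$. Dissipativity means $\nu>1$, so~\eqref{eq:Sflow} follows. Away from $\xi=0$ we have $D_n\to D$ in $C^\infty$. Hence $\xi^2(SD_n-SD)$ and its $\xi\partial_\xi$-derivatives tend to zero uniformly as $n\to\infty$. Finally, $\xi^2SD$ is holomorphic and bounded in a smaller sector, which gives tameness.
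\end{proof}

\section{Thin bands}\label{sec:thin}

A \emph{band} is an embedded closed annulus without singular points, bounded by one closed orbit on the left and another on the right. Its \emph{width} is the total length of its intersection with $\Sigma'$. Widths are bounded by the length $|\Sigma'|$.

Call a sequence $(X_n,A_n,B_n)$ \emph{crowded} if $X_n\to X$, the sets $B_n\subset A_n$ are bands of $X_n$ with a common right boundary $\gamma_n$, the width of $B_n$ tends to zero, and the number of closed orbits in $B_n$ tends to infinity.

\begin{lemma}\label{lem:main}
After passing to a subsequence of a crowded sequence, there are intervals $E_n=[e_n,e_n+c]\subset\Sigma'$ with $e_n\in\gamma_n$ and $E_n\cap A_n=\{e_n\}$, such that the Poincar\'e map of $\gamma_n$ tends to the identity in $C^\infty$ on a neighborhood of $E_n$ of fixed size.
\end{lemma}

\begin{proof}
\emph{Step 1: the base point.} For $x\in\gamma\cap\Sigma$, let $I(x)$ be the component of $B\cap\Sigma'$ containing $x$. It is an interval of length $o(1)$ with right end $x$, and it joins the two boundary orbits. Each closed orbit in $B$ separates $B$, and so meets $I(x)$ exactly once.

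Let $s(x)$ be the distance from $x$ to the nearest other point of $\gamma$ on the same segment of $\Sigma'$, or infinity if there is none. Put
$$r(x)=\min\bigl(\delta/4,\ \max(|I(x)|,s(x))\bigr).$$
Start from a point of $\gamma$ in the middle half of a segment. Whenever there is $x'\in\gamma$ with $|x'-x|<4r(x)$ and $r(x')<r(x)/2$, replace $x$ by $x'$. The total displacement is at most $2\delta$, so for small $\delta$ we stay well inside $\Sigma$. The process stops at some point $p$.

Write $r=r(p)$, $I=I(p)$ and $Y_0=(p-4r,p+4r)$. Then $|I|\le r$. Each point of $\gamma\cap Y_0$ has on its left an open interval of length $r/2$ that misses $\gamma$. Hence $Y_0$ contains at most $17$ points of $\gamma$.

\emph{Step 2: pulling back.} Let $p=x_0,x_1,\dots,x_q=p$ be the points of $\gamma\cap\Sigma$ in backward time order. Let $F_j$ be the step from $x_j$ to $x_{j-1}$, and put $h_0=\mathrm{id}$ and $h_j=F_j^{-1}\circ h_{j-1}$. Let $Y_j\ni p$ be the largest open subinterval of $Y_{j-1}$ on which $h_j$ is defined and $|h_j-x_j|<\delta$. No separatrix meets $B$, so $I\subset Y_q$ and $h_j(I)=I(x_j)$. Every closed orbit in $B$ gives a fixed point of $h_q$ in $I$.

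The interval $T_j=h_j(Y_j)$ contains $x_j$ and at most $17$ points of $\gamma$ in all. If it contains a point $z$, then $x_j$ is among the $17$ points of $\gamma$ nearest to $z$ on one side. So the $T_j$ cover each point at most $35$ times, and
$$\sum|T_j|\le35|\Sigma'|,\qquad \sum|T_j|^2\le70\,\delta\,|\Sigma'|.$$
We fix $\delta$ so small that, by~\eqref{eq:Sflow}, Lemma~\ref{lem:koebe} applies:
\begin{equation}\label{eq:K}
|Nh_j(z)|\le 8/\dist(z,\partial Y_j).
\end{equation}
If $Y_j\ne Y_{j-1}$, then either $|T_j|\ge\delta$, or $T_{j-1}$ contains one of the finitely many points at which a corner is cut. So this happens at most $L$ times, with $L$ independent of $n$.

\emph{Step 3: the band cannot close up.} We claim that $Y_q$ contains no point of $A$ to the right of $p$. Otherwise let $p'$ be the first such point. It lies on the left boundary of $A$. If $h_q(p')\ne p'$, then iterating $h_q$ or $h_q^{-1}$ gives infinitely many points of this closed orbit in $[p,p']$. So $h_q$ preserves $[p,p']$, and the union of the orbits through $[p,p']$ is compact.

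This union covers the outer sides of both boundary orbits of $A$. Together with $A$ it forms an open and closed set without singular points. That is impossible, because the surface is connected and $X_n$ has a singular point. The same argument with $\gamma$ in place of $A$, on both sides of $p$, shows that $Y_q\cap\gamma=\{p\}$.

\emph{Step 4: some preimage is long.} The map $h_q$ has at least four fixed points in $I$, so $h_q'=1$ at three points. By~\eqref{eq:convex}, $Sh_q(y)=0$ for some $y\in I$. Put
$$\lambda_j=h_j'(y),\quad d_j=d(h_j(y)),\quad \rho_j=\dist(y,\partial Y_j),\quad \rho=\rho_q .$$
From~\eqref{eq:chain} and~\eqref{eq:Sflow}, and from~\eqref{eq:K}, we get respectively
\begin{equation}\label{eq:sums}
\sum_{j\ge1}(\lambda_j/d_j)^2\le C\sum_{j\ge0}\lambda_j^2,\qquad \rho\sum_{j\ge0}\lambda_j\le C\sum_{j\ge0}|T_j|\le C .
\end{equation}
We now show that
\begin{equation}\label{eq:lower}
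\rho^2\sum_{j\ge0}\lambda_j^2\ge c .
\end{equation}
If $\rho>2r$, then Step 3 gives $s(p)>r$. Hence $r=\delta/4$, and the term $\lambda_0=1$ suffices.

Otherwise $\rho\le\frac23\rho_0$, since $\rho_0\ge3r$. Then $\rho_j\le(2/3)^{1/L}\rho_{j-1}$ for some $j$. For the last such $j$ we have $\rho\ge\frac23\rho_j$. Let $b$ be an end of $Y_j$ at distance $\rho_j$ from $y$. By~\eqref{eq:K}, $h_{j-1}$ has bounded distortion between $y$ and $b$, so
$$\ell:=|h_{j-1}(b)-h_{j-1}(y)|\le C\lambda_{j-1}\rho .$$
There are two possible reasons for the new end $b$.
\begin{itemize}
\item If $|h_j(b)-x_j|=\delta$, then $|h_j(b)-h_j(y)|\ge\delta/2$. Equicontinuity of the inverse steps gives $\ell\ge c$, so $\lambda_{j-1}\rho\ge c$.
\item If $F_j$ is a corner and $h_{j-1}(b)$ lies on its unstable separatrix, Lemma~\ref{lem:steps} gives $\lambda_j/d_j\ge c\lambda_{j-1}/\ell\ge c/\rho$. Now use the first inequality in~\eqref{eq:sums}.
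\end{itemize}
This proves~\eqref{eq:lower}. Comparing it with the second inequality in~\eqref{eq:sums}, we find $k$ with $c\le\lambda_k\rho\le C$.

\emph{Step 5: the limit.} All $h_j$ have bounded distortion on $|z-y|\le\rho/2$. Since $|h_k(I)|\to0$, it follows that $|I|=o(\rho)$. Since $h_q(I)=I$, \eqref{eq:K} gives $\lambda_q\to1$.

By~\eqref{eq:K} and~\eqref{eq:sums}, Lemma~\ref{lem:analytic} applies to the maps $u\mapsto h_j(y+\rho u)$. So $(h_q(y+\rho u)-y)/\rho$ converges near $u=0$ to an analytic map. The number of its fixed points near $0$ tends to infinity, so the limit is the identity. By the same lemma, $h_k(y+\rho u)$ converges near $0$ to a diffeomorphism.

Therefore $h_kh_qh_k^{-1}$, the inverse Poincar\'e map of $\gamma$ at $e_n=x_k$, tends to the identity on a neighborhood of $e_n$ of fixed size. By Step 3 and the invariance of $A$, the right half of this neighborhood meets $A$ only at $e_n$.
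\end{proof}

\section{Growth of bands}\label{sec:growth}

\begin{proof}[Proof of Theorem~\ref{thm:flows}]
Suppose that $X_n\to X$ and that $X_n$ has at least $n$ closed orbits. Cut the surface along $n$ of them. By the Poincar\'e--Hopf formula, the pieces without singular points are annuli, and the other pieces have boundedly many boundary components in total. So there are rows of adjacent annuli whose length tends to infinity.

Divide such a row into many long subrows. One of them, $B_n$, has width $o(1)$. A short component of $B_n\cap\Sigma'$ shows that $B_n$ has one left and one right boundary orbit. Thus $(X_n,B_n,B_n)$ is crowded.

Let $W$ be the supremum of $\liminf(\text{width of }A_n)$ over all crowded sequences. It is finite. By the diagonal process there is a crowded sequence in which the width of $A_n$ tends to $W$. Take the intervals $E=E_n$ given for it by Lemma~\ref{lem:main}, and let $R$ be the Poincar\'e map of $\gamma$.

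For $z\in E$, the orbit arc from $z$ to $R(z)$ has no interior point in $E$. Indeed, suppose that $z'$ is such a point, and move $z$ to the left. The intersection persists and $z'$ moves to the left too. It stays interior to the arc, because return times to $\Sigma'$ are bounded below. It cannot reach $e_n$ before $z$ does, because $E\cap\gamma=\{e_n\}$. At $z=e_n$ we find that $\gamma$ meets $E$ twice in one period, which is false.

Choose diffeomorphisms $\chi_n$ of $E$ that equal the identity near its ends, equal $R^{-1}$ on its middle third, and tend to the identity in $C^\infty$. Change $X_n$ in a flow box over $E$ of small fixed time length, so that the holonomy across the box is composed with $\chi_n$. The new fields $X_n'$ can be chosen to converge to $X$, and they equal $X_n$ on $A_n$.

By the above, the first return map of $X_n'$ on the left two thirds of $E$ is $R\circ\chi_n$. It fixes $e_n$ and every point of the middle third. So the orbits through the left half of $E$ fill a band that meets $A_n$ exactly along $\gamma$. Let $A_n'$ be the union of the two bands.

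Near the right boundary of $A'_n$ all orbits are closed. A sufficiently thin collar $B_n'$ of this boundary therefore gives a crowded sequence $(X_n',A_n',B_n')$. But the width of $A_n'$ exceeds that of $A_n$ by at least $c/2$. This contradicts the definition of $W$.
\end{proof}

\section{Chains of intervals}\label{sec:chains}

We turn to maps of the circle $\mathbb R/\mathbb Z$. Let $P_n\to P$ in $C^\infty$, where $P$ is analytic and not constant. We need distortion estimates that survive the splitting of degenerate critical points. Estimates with this purpose were developed by Kozlovski~\cite{K2}; we derive the form that Lemma~\ref{lem:analytic} requires.

Put the sequence in a smooth family. Near a zero of $P'$ of order $k$, the Malgrange preparation theorem~\cite{Ma} writes $P_n'$ as a monic polynomial of degree $k$ times a nonvanishing function, both depending smoothly on the parameter. The roots of these polynomials form a conjugation-invariant multiset $\cZ_n\subset\mathbb C/\mathbb Z$ of fixed size, which tends to the critical set of $P$. We have
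\begin{equation}\label{eq:prep}
NP_n(x)=\sum_{\zeta\in\cZ_n}\pi\cot\pi(x-\zeta)+v_n(x),
\end{equation}
where $v_n$ converges in $C^\infty$ to an analytic function $v$. Put
$$d(x)=\min(1,\dist(x,\cZ_n)),\qquad w(x)=1+\sum_{\zeta\in\cZ_n}\frac{|\im\zeta|}{\dist(x,\zeta)^2},\qquad \omega=w\,dx .$$
The total mass of $\omega$ is bounded. The maps $P_n$ are tame with this $d$: the holomorphic part of $SP_n$ is obtained by replacing $v_n$ with $v$ in~\eqref{eq:prep}.

\begin{lemma}\label{lem:Smap}
If $T$ is an interval with $\omega(T)<1/10$, then at its noncritical points
\begin{equation}\label{eq:Smap}
SP_n\le C\bigl(\inf\nolimits_Tw\bigr)^2-\frac1{2d^2}.
\end{equation}
Every nonreal $\zeta\in\cZ_n$ with $\re\zeta\in T$ satisfies $|\im\zeta|>|T|$.
\end{lemma}

\begin{proof}
Using the representative of each $\zeta$ nearest to $x$, we have $SP_n\le(NP_n)'=-\sum\re\,(x-\zeta)^{-2}+O(1)$. Write $\zeta=a\pm ib$ with $b\ge0$. If $b=0$ or $T$ misses $[a-2b,a+2b]$, then $\re\,(x-\zeta)^{-2}\ge\frac35|x-\zeta|^{-2}$ on $T$.

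In the remaining case, note that $w\ge1/10b$ on $[a-3b,a+3b]$. So $T$ lies in this interval, $|T|<b$, and
$$-\re\,(x-\zeta)^{-2}\le 2b^{-2}-|x-\zeta|^{-2}\le200\bigl(\inf\nolimits_Tw\bigr)^2-|x-\zeta|^{-2}.$$
It remains to sum over $\zeta$.
\end{proof}

A \emph{chain} is a sequence of open arcs $J_0,\dots,J_m$, each shorter than $1$, in which $J_j$ is a component of $P_n^{-1}(J_{j+1})$. Consider two chains $J_j\subset T_j$ and an orbit $x_j\in J_j$. We say that there is \emph{room at $j$} if the two components of $J_j\setminus\{x_j\}$ and the two components of $T_j\setminus J_j$ all have length at least $c|J_j|$. The \emph{rescaled coordinate} at $j$ is $(x-x_j)/|J_j|$. Put
$$\theta=\max_{j<m}\ |J_j|\inf_{J_j}w .$$

\begin{lemma}\label{lem:chain}
Suppose that the $T_j$ cover each point at most $C$ times and that there is room at $m=m(n)$. After passing to a subsequence, the following holds.
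\begin{enumerate}
\item There is room at $0$, and the rescaled $J_0$ tends to a closed interval $J$.
\item In rescaled coordinates, $P_n^m$ converges in $C^\infty$ near $J$ to a nonconstant analytic map $\Phi$.
\item If $\theta\to0$, then $S\Phi\le0$ at the noncritical points of $J$. Moreover, each critical value of $\Phi|_J$ is a limit of rescaled points $P_n^{k_n}(\re\zeta_n)$ with $\zeta_n\in\cZ_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. Call $j$ exceptional if $T_j$ contains a critical point or $\omega(T_j)\ge\delta$. The number of exceptional indices is bounded. They split $P_n^m$ into boundedly many blocks, each of which is a single iterate or a run of nonexceptional iterates.

It suffices to treat one block and then work backwards from $m$. Indeed, convergence and property 3 pass to compositions. Convergence also gives a Lipschitz bound near $J$. As ends of $J_0$ go to ends of $J_m$, this bound yields room at $0$, and the limit is not constant.

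\emph{A single iterate.} If $|J_0|\ge c$, the limit is a rescaling of $P$, and $\theta\ge c$. Let $|J_0|\to0$. By~\eqref{eq:prep}, a constant multiple of $P_n'$ converges in the rescaled coordinate to a monic polynomial. Its roots are the finite limits of the rescaled points of $\cZ_n$. Room at $1$ gives $c|J_1|\le|P_n(J_0)|\le|J_1|$. So the rescaled map converges to a nonconstant polynomial $\Phi$ whose critical points are these roots. If $\theta\to0$, all the roots are real. Then $S\Phi\le(N\Phi)'\le0$, and property 3 follows.

\emph{A nonexceptional run.} Now $P_n^{m-j}\colon T_j\to T_m$ is a diffeomorphism. Let $g_j$ be its inverse, written as a function of the rescaled coordinate at $m$. By~\eqref{eq:Smap}, the sum in Lemma~\ref{lem:koebe} is at most $C\sum_{j<m}\omega(T_j)^2\le C\delta$, so that lemma applies if $\delta$ is small.

Let $Y$ be a small fixed neighborhood of the rescaled $J_m$, well inside the rescaled $T_m$. On $Y$ we have $|Ng_j|\le C$ and $c|J_j|\le|g_j'|\le C|J_j|$. By~\eqref{eq:chain} and~\eqref{eq:Smap},
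\begin{equation}\label{eq:Sg}
Sg_0\ge\frac12\sum_{j<m}\left(\frac{g_j'}{d(g_j)}\right)^2-C\theta\sum_{j<m}\omega(J_j).
\end{equation}
The last term is $O(\theta)$, and $\theta$ is bounded. Since $Sg_0\le(Ng_0)'$, the first sum has bounded integral over $Y$.

Each $\zeta\in\cZ_n$ is at distance at least $c|J_j|$ from $g_j(Y)$. If $\re\zeta\notin T_j$, this follows from bounded distortion on a slightly larger interval. Otherwise it follows from Lemma~\ref{lem:Smap}. So each term of the first sum varies on $Y$ by a bounded factor, and the sum is bounded pointwise.

Lemma~\ref{lem:analytic} now applies at all interior points of $Y$. It shows that the rescaled $g_0$ converges to an analytic diffeomorphism, whose inverse is $\Phi$. If $\theta\to0$, then~\eqref{eq:Sg} gives $S\Phi\le0$.
\end{proof}

Applied to the part of the chain from any $j=j(n)$ to $m$, the lemma gives room at $j$. It therefore also applies to the part from $0$ to $j$.

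\section{Shape of the return map}\label{sec:shape}

In this section no $P_n$ is a diffeomorphism. The arcs between consecutive points of a periodic orbit are called its \emph{gaps}.

\begin{lemma}\label{lem:gaps}
Let $O$ be an orbit of period $q\ge3$ of a smooth circle map $Q$. If $Q^{2q}$ maps each of two adjacent closed gaps diffeomorphically onto itself, then $Q$ is a diffeomorphism.
\end{lemma}

\begin{proof}
Call a gap with this property good. The image of a good gap is an arc with ends in $O$. It has no interior point in $O$, as we see by applying $Q^{2q-1}$. So it is a gap, and it is good. Thus $Q$ permutes the good gaps. If both gaps at $x\in O$ are good, so are both gaps at $Q(x)$. Hence all gaps are good, and $Q$ permutes them by diffeomorphisms.
\end{proof}

\begin{lemma}\label{lem:types}
There is $M$ such that, for large $n$, every nonrepelling orbit $O$ of $P_n$ of period $q\ge M$ has one of the following properties, where $R=P_n^{2q}$.
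\begin{itemize}
\item[(a)] For some $x\in O$ and $s>0$, the interval $H=[x-s,x+s]$ contains at most $M$ points of $O$ and at most $M$ fixed points of $R$. Also $s\inf_Hw\ge1/M$, and on $H$ either $0<R'\le2$ or $|R'|<1$.
\item[(b)] For some $\zeta\in\cZ_n$ the orbit of $\re\zeta$ converges to a periodic orbit $O_\zeta$. Some arc, possibly a point, joins $O$ to $O_\zeta$, is mapped homeomorphically onto itself by $R$, and contains at most $M$ periodic points.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to take any sequence of nonrepelling orbits with $q\to\infty$ and find a subsequence for which (a) or (b) holds with a fixed $M$.

\emph{Step 1: the scale.} Take a shortest arc containing five points of $O$. Let $r^*\to0$ be its length and $p$ the third of these points. Let $V_j(\rho)$, $0\le j\le2q$, be the components of preimages along the orbit of $p$, ending with $V_{2q}(\rho)=(p-\rho,p+\rho)$.

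For $\rho\le Cr^*$ the last interval contains boundedly many points of $O$. So do all the others, since $P_n$ is injective on $O$. They therefore form a chain and, as in Step 2 of Lemma~\ref{lem:main}, cover each point boundedly often. So Lemma~\ref{lem:chain} applies with $J_j=V_j(\rho)$ and $T_j=V_j(2\rho)$. Put
$$r=\sup\{\rho\in(0,r^*]:\ |V_0(\rho)|\ge\rho/2\}.$$
The set is nonempty because $0\le R'(p)\le1$. By monotonicity $|V_0(r)|\ge r/2$, and by definition
\begin{equation}\label{eq:max}
|V_0(2r)|\ge r\quad\Longrightarrow\quad r^*<2r .
\end{equation}

For each integer $t\ge2$ the ratio $|V_0(tr)|/r$ is bounded. Otherwise Lemma~\ref{lem:chain} gives $R'\to0$ on $[p-2r,p+2r]$ along a subsequence. By~\eqref{eq:max} this interval contains other points of $O$. They are fixed by $R$, a contradiction.

Lemma~\ref{lem:chain} and the diagonal process now show that $(R(p+ru)-p)/r$ converges to an analytic map $\Phi$ on an open interval $U\ni0$. This interval is the union of the limits of $(V_0(tr)-p)/r$. We have $\Phi(0)=0$ and $0\le\Phi'(0)\le1$. At the ends of the $t$-th interval $|\Phi|=t$, so $\Phi$ is unbounded on each side of $0$.

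\emph{Step 2.} The inequality $0<\Phi'\le1$ cannot hold on the whole of $U\cap[0,\infty)$. If it did, unboundedness would give $U\supset[0,\infty)$, and~\eqref{eq:max} would give $r^*<2r$. Then $R$ would be a diffeomorphism on $[p,p+2r]$, which contains three consecutive points of $O$. This contradicts Lemma~\ref{lem:gaps}. The same holds to the left of $0$. In particular, $\Phi\ne\mathrm{id}$.

\emph{Step 3.} Let $\theta(t)$ be the number $\theta$ of the chain $V_j(tr)$. Suppose that $\theta(t)\ge c$ for some $t$, along a subsequence. Let the maximum be attained at $j$, and put $x=P_n^j(p)$.

Rescale by $r$ at $p$ and by $|V_j(tr)|$ at $x$. Then $P_n^j$ and $P_n^{2q-j}$ converge near $0$ to analytic maps $\alpha$ and $\beta$ with $\beta\circ\alpha=\Phi$. So $R$ near $x$ converges to $\alpha\circ\beta$. This map is not the identity, and its derivative at $0$ lies in $[0,1]$. Thus (a) holds, with $s$ a small fixed multiple of $|V_j(tr)|$.

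\emph{Step 4.} Otherwise $\theta(t)\to0$ for all $t$, and $S\Phi\le0$ at the noncritical points of $U$. We use Singer's argument~\cite{Si}.

If $\Phi'(0)=0$, then by Lemma~\ref{lem:chain} an iterate of some $\re\zeta$ lies at distance $o(r)$ from $p$, where $R$ is a contraction. So (b) holds with $O_\zeta=O$.

Let $\Phi'(0)>0$. By~\eqref{eq:convex}, $(\Phi')^{-1/2}$ is convex up to the nearest critical points. It is at least $1$ at $0$, hence at least $1$ on one side of $0$, say on the right. By Step 2 there is a first critical point $b>0$, and $0<\Phi(b)<b$.

Fix $b'\in(\Phi(b),b)$. For large $n$, $R$ is increasing on $[p,p+b'r]$, maps this interval into itself, and has boundedly many fixed points in it. By Lemma~\ref{lem:chain}, the interval contains an iterate of some $\re\zeta$. This iterate converges under $R$ to a fixed point $y$, and the arc $[p,y]$ gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
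The theorem is trivial if $P$ is constant or a diffeomorphism. Otherwise suppose that $P_n\to P$, that no $P_n$ is a diffeomorphism, and that $P_n$ has at least $n$ nonrepelling periodic orbits. We bound the size of any finite set of such orbits.

Take $M$ from Lemma~\ref{lem:types}. No iterate of $P$ is the identity, so the number of orbits of period less than $M$ is bounded.

Consider the orbits of type (b) with a given $\zeta$, and fix $y\in O_\zeta$. Replacing each arc by one of its images, we may assume that it ends at $y$. On each side of $y$ the longest arc contains all the others. So there are at most $2M$ such orbits.

For each orbit of type (a), mark its point $x$. Divide the circle into boundedly many arcs of $\omega$-measure less than $2^{-M-2}/M$. Among the marked points in one arc, let $x$ have the smallest $s$, and let $R$ and $H$ belong to $x$.

Any other marked point $x'$ in this arc satisfies $|x'-x|\le2^{-M-2}s$. Hence $x',R(x'),\dots,R^M(x')$ all lie within $s/4$ of $x$. They lie in the interval that (a) assigns to $x'$, so two of them coincide. Thus $x'$ has a periodic $R$-orbit inside $H$. As $R$ is increasing or contracting there, $R(x')=x'$. So each arc contains at most $M$ marked points. The total number of orbits is bounded, a contradiction.
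\end{proof}

\section{Families and diffeomorphisms}\label{sec:fam}

\begin{proof}[Proof of Corollary~\ref{cor:HA}]
Let $\mathcal G$ be the set of members of the class near which the number in question is bounded within the class. It is open, and by Theorems~\ref{thm:flows} and~\ref{thm:maps} it contains all analytic members. In case 2 we use that consecutive repelling periodic points are separated by a nonrepelling one, so that at least half of the periodic orbits are nonrepelling.

Since the base is compact, the families with values in $\mathcal G$ form an open set, and each has a uniform bound. It remains to approximate any smooth family by one whose members are analytic. Classes 1 and 3 are open, so for them this is the usual analytic approximation. In class 2, let $a_i(t)$ be the critical points and write
$$P_t'(x)=u_t(x)\prod_i\sin^{2k_i}\pi(x-a_i(t)),\qquad u_t>0 .$$
Replace $u_t$ by a long partial sum of its Fourier series, multiply it by a function of $t$ so that the integral of the product is $1$, and integrate.
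\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Let orientation preserving diffeomorphisms $P_n\to P$ have at least $n$ periodic orbits, of period $q=q(n)$. We must find a subsequence along which $(P_n^q)'\to1$ uniformly. If $q$ is constant along a subsequence, then $P^q=\mathrm{id}$ and we are done.

Let $q\to\infty$, and let $G=[p,p+r]$ be a shortest gap of one periodic orbit. Pull back $(p-2r,p+2r)\subset(p-4r,p+4r)$ for $q$ steps along the orbit of $p$. Lemma~\ref{lem:chain} applies as before. Since $P_n^q(G)=G$, it gives $r\le|J_0|\le Cr$.

Every periodic orbit meets $G$, so the analytic limit of $(P_n^q(p+ru)-p)/r$ near $[0,1]$ is the identity. For any $j=j(n)<q$, the rescaled maps $P_n^j$ and $P_n^{q-j}$ have limits $\alpha$ and $\beta$ with $\beta\circ\alpha=\mathrm{id}$. So $\alpha$ has no critical points, and conjugating by $P_n^j$ gives $(P_n^q)'\to1$ on $P_n^j(G)$. These gaps cover the circle.
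\end{proof}

\end{document}
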